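\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lo}{\mathbb L}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\mean}{\vec{\mathbf H}}
\newcommand{\Wop}{\mathbf W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pf}[1]{\noindent{\bf Proof#1:}\\}
\newcommand{\eop}{\hspace*{\fill}$///$\medskip}
\newcommand{\rem}{\noindent{\bf Remark:}\\}
\newcommand{\eor}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Energy quantization and rigidity below $8\pi$\\[1mm]
for spheres in arbitrary codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
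{\bf Abstract:}
Lamm and Sch\"atzle \cite{LS} estimated the distance of a surface in $\R^n$ from a round sphere by its tracefree second fundamental form $A^0$, and pointed out that their parametrization theorem cannot hold beyond $\|A^0\|_{L^2}^2=8\pi$. We show that, in every codimension, this is also the first level at which the Willmore functional on spheres can have a non-round critical point. More generally, the energy of every Willmore sphere in $\R^n$ is an integer multiple of $4\pi$. The proof is topological and uses no classification. As consequences we obtain, for all $n$, a linear rigidity estimate for nearly critical spheres below $8\pi$, the convergence of the Willmore flow of spheres below $8\pi$, and the compactness of Willmore tori below $8\pi$.
\end{quote}

\section{Introduction}\label{intro}

Let $f:\Sigma\to\R^n$, $n\ge3$, be a smooth immersion of a closed connected surface. We write $g,\mu,A$ for its metric, area measure and second fundamental form, and put $\mean=g^{ij}A_{ij}$ and $A^0=A-\frac12\mean g$. The Willmore energy satisfies
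\begin{equation}\label{gb}
\W(f):=\frac14\int_\Sigma|\mean|^2\dd\mu
=\frac12\|A^0\|_{L^2}^2+2\pi\chi(\Sigma)
=\frac14\|A\|_{L^2}^2+\pi\chi(\Sigma).
\end{equation}
For spheres, the conditions $\W(f)<8\pi$ and $\|A^0\|^2_{L^2}<8\pi$ are therefore the same.

De Lellis and M\"uller \cite{DM1,DM2} for $n=3$, and Lamm and Sch\"atzle \cite{LS} for all $n$, proved that an embedded surface of area $4\pi$ carries a measurable unit normal field $\mathcal N$ with
\begin{equation}\label{ls}
\|A-\mathcal Ng\|_{L^2}\le C_n\|A^0\|_{L^2}.
\end{equation}
They also constructed conformal parametrizations which are $W^{2,2}$-close to a round sphere. In \cite{LS} this is done for spheres with $\|A^0\|_{L^2}^2$ below $8\pi$, $16\pi/3$ and $4\pi$ when $n=3$, $n=4$ and $n\ge5$ respectively. Two spheres joined by a catenoidal neck show that $8\pi$ cannot be exceeded.

It is natural to ask whether the round sphere governs the whole range $\W<8\pi$ in every codimension, in the sense that decreasing the energy always leads to it. The possible obstructions are the Willmore spheres, that is, the immersed spheres solving
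\begin{equation}\label{will}
\Wop(f):=\Delta^\perp\mean+Q(A^0)\mean=0,
\qquad Q(A^0)\nu:=g^{ik}g^{jl}\langle A^0_{ij},\nu\rangle A^0_{kl}.
\end{equation}

For $n=3$, Bryant \cite{Bry} identified these with inverted minimal surfaces, so that their energies are multiples of $4\pi$. For $n=4$ the same quantization follows from the classification in \cite{Ej,Mo}. Ejiri \cite{Ej} also treated, in any codimension, the Willmore spheres which possess a dual surface, but not all of them do \cite{DW}. The case $n=5$ was classified by Ma, Wang and Wang \cite{MWW}, and a recent preprint of Ma, Pedit and Wang \cite{MPW} describes the general case through harmonic sequences. The quantization has been expected to hold for all $n$, but we know of no earlier proof. It is our main result.

\begin{theorem}\label{thm.quant}
Let $n\ge3$ and let $f:S^2\to\R^n$ be a smooth Willmore immersion. Then
\[
\W(f)\in\{4\pi,8\pi,12\pi,\dots\},
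\qquad\text{equivalently}\qquad \|A^0\|_{L^2}^2\in8\pi\Z .
\]
In particular, if $\W(f)<8\pi$, then $f$ parametrizes a round sphere.
\end{theorem}

\rem
For $n\ge4$ every value $4\pi k$ occurs. For $k\ge2$, invert the holomorphic curve $z\mapsto(z,\sum_{j=1}^{k-1}(z-j)^{-1})$ in $\mathbb C^2$, which has $k$ planar ends. Passing to the double cover, we also see that Willmore projective planes have energy in $2\pi\Z$. Hence their only critical value below $8\pi$ is the minimum $6\pi$ found in \cite{LY}. We make no assertion about branched spheres.
\eor

The gap below $8\pi$ holds in a quantitative form.

\begin{theorem}\label{thm.rigid}
Let $f:S^2\to\R^n$ be a smooth immersion with $\mu(S^2)=4\pi$ and $\|A^0\|_{L^2}^2\le8\pi-\tau$ for some $\tau>0$. Then
\[
\|A^0\|_{L^2}\le C(n,\tau)\,\|\Delta^\perp\mean+Q(A^0)\mean\|_{L^2}.
\]
\end{theorem}

\rem
Such an $f$ is an embedding by \cite{LY}. By (\ref{ls}), the right-hand side therefore also controls $\|A-\mathcal Ng\|_{L^2}$. When it is small, it controls the $W^{2,2}$-distance to a round sphere by \cite[Theorem 1.2]{LS}. A linear estimate for nearly constant mean curvature, in place of a nearly vanishing Willmore operator, is given in \cite{BZ}.
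\eor

Kuwert and Sch\"atzle proved the next theorem for small $\|A^0\|_{L^2}$ in any codimension \cite{KS01}, and up to $8\pi$ for $n=3$ \cite{KS04}. Their method extends to $n=4$ by \cite{Mo} and the removability theorems in \cite{KS07,Ri08}. For general $n$ it lacked the gap in Theorem \ref{thm.quant}.

\begin{theorem}\label{thm.flow}
Let $n\ge3$ and let $f_0:S^2\to\R^n$ be a smooth immersion with $\W(f_0)<8\pi$. Then the Willmore flow $\partial_tf=-\Wop(f)$ starting at $f_0$ exists for all times and converges smoothly to a round sphere.
\end{theorem}

\rem
The threshold is optimal for every $n$. For $n\ge4$, the example above with $k=2$ is a non-round stationary solution of energy $8\pi$. For $n=3$, see Blatt \cite{Bl}. The conclusion still holds when $\W(f_0)=8\pi$ and $f_0$ is not Willmore, as the energy then drops at once.
\eor

Finally we remove the restriction on the codimension from the compactness theorem for tori, proved in \cite{KS04} for $n=3$ and in \cite{Ri08} for $n=4$.

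\begin{theorem}\label{thm.tori}
Let $n\ge3$, $\tau>0$, and let $f_j:T^2\to\R^n$ be Willmore immersions with $\W(f_j)\le8\pi-\tau$. After M\"obius transformations and reparametrizations, a subsequence converges smoothly to a Willmore embedding of $T^2$.
\end{theorem}

We describe the proof of Theorem \ref{thm.quant}. The conformal Gau\ss\ map of a Willmore surface is a harmonic map into a Lorentzian Grassmannian \cite{Bry,Ej}. It therefore determines a circle of flat connections \cite{Uh,He}. Over $S^2$ these can be integrated to a family of maps $\Phi_\theta$ into the M\"obius group. We integrate the closed form $\tr(\Phi^{-1}d\Phi)^3$ over this family and obtain a multiple of $\|A^0\|_{L^2}^2$. The periods of this form are known, so the energy is quantized.

For compact groups, the energy spectrum of harmonic spheres was determined by Valli \cite{Va}, and its expression as a degree is found in Segal \cite{Se}; see also Hitchin \cite{Hi} on the Wess--Zumino term. Two observations make this idea work here. First, the computation needs neither a definite metric nor a factorization into unitons, so the non-compact target causes no difficulty. Second, the full circle would only give $\W\in2\pi\Z$, which leaves the value $6\pi$ open. We use half of the circle and close it up with a null-homotopy of the conformal Gau\ss\ map, along which the form vanishes. The gain of a factor two parallels Barbosa's improvement \cite{Ba} of Calabi's theorem \cite{Ca} on the area of minimal spheres.

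In \S\ref{gauss} we compute the energy, the equation and the homotopy class of the conformal Gau\ss\ map, and in \S\ref{quant} we prove Theorem \ref{thm.quant}. In \S\ref{limit} we study limits of nearly critical immersions, following the blow-up and inversion scheme of \cite{KS04}. The remaining theorems are proved in \S\ref{round}. The analytical results which we quote are stated in the appendix as (A1)--(A7).

\section{The conformal Gau\ss\ map}\label{gauss}

Let $\Lo=\R^n\oplus\R e_0\oplus\R e_\infty$, where $e_0,e_\infty$ are null vectors orthogonal to $\R^n$ with $\langle e_0,e_\infty\rangle=-1$. This is a Lorentzian space of signature $(n+1,1)$. We denote by $\G$ the manifold of orthogonal projections of $\Lo$ onto spacelike subspaces of dimension $n-2$, and by $v\otimes w$ the endomorphism $x\mapsto\langle w,x\rangle v$. For a smooth map $P:(\Sigma,g)\to\G$ we put
\[
E(P):=\int_\Sigma g^{ij}\tr(\partial_iP\,\partial_jP)\dd\mu ,
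\]
and we call $P$ harmonic if $[P,\Delta_gP]=0$.

Given an immersion $f:\Sigma\to\R^n$ and a normal vector $\nu$, we define
\[
F:=e_0+f+\tfrac12|f|^2e_\infty,
\qquad
Y_\nu:=\nu+\langle f,\nu\rangle e_\infty+\tfrac12\langle\mean,\nu\rangle F .
\]
Since $\partial_iF=\partial_if+\langle f,\partial_if\rangle e_\infty$, we have
\begin{equation}\label{prod}
\begin{gathered}
\langle F,F\rangle=\langle F,\partial_iF\rangle=\langle Y_\nu,F\rangle=\langle Y_\nu,\partial_iF\rangle=0,\\
\langle\partial_iF,\partial_jF\rangle=g_{ij},\qquad
\langle Y_\nu,Y_{\nu'}\rangle=\langle\nu,\nu'\rangle .
\end{gathered}
\end{equation}
So $\nu\mapsto Y_\nu$ maps each normal space isometrically onto a spacelike subspace of $\Lo$. The projection $P_f:\Sigma\to\G$ onto this subspace is the conformal Gau\ss\ map. The following proposition is classical. We include the proof because the exact constant matters.

\begin{proposition}\label{prop.harm}
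We have $E(P_f)=2\|A^0\|_{L^2}^2$. If $f$ is Willmore, then $P_f$ is harmonic.
\end{proposition}

\pf{}
For a normal field $\nu$, the Weingarten equation $\partial_i\nu=\nabla_i^\perp\nu-g^{jk}\langle A_{ij},\nu\rangle\partial_kf$ gives
\[
\partial_iY_\nu=Y_{\nabla_i^\perp\nu}+B_i\nu,
\qquad
B_i\nu:=-g^{jk}\langle A^0_{ij},\nu\rangle\partial_kF+\tfrac12\langle\nabla_i^\perp\mean,\nu\rangle F .
\]
By (\ref{prod}), $B_i\nu$ lies in the kernel of $P:=P_f$.

Fix $p\in\Sigma$, normal coordinates at $p$, and an orthonormal normal frame $\nu_a$ with $\nabla^\perp\nu_a(p)=0$. Write $Y_a=Y_{\nu_a}$, so that $P=\sum_aY_a\otimes Y_a$. The terms containing the normal connection cancel by antisymmetry, and near $p$ we get
\begin{equation}\label{dP}
\partial_iP=\sum_a\big(B_i\nu_a\otimes Y_a+Y_a\otimes B_i\nu_a\big).
\end{equation}
At $p$, (\ref{prod}) yields
\[
\sum_i\tr(\partial_iP\,\partial_iP)=2\sum_{i,a}\langle B_i\nu_a,B_i\nu_a\rangle=2|A^0|^2 ,
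\]
which is the first assertion.

Next we put $Z_a:=\sum_i\partial_i(B_i\nu_a)$ at $p$. By the Codazzi equation $\sum_i\nabla_i^\perp A^0_{ij}=\frac12\nabla_j^\perp\mean$, the multiples of $\partial_jF$ in $Z_a$ cancel, and
\[
Z_a=-\sum_{i,j}\langle A^0_{ij},\nu_a\rangle\partial_{ij}F+\tfrac12\langle\Delta^\perp\mean,\nu_a\rangle F .
\]
At $p$ we have $\partial_{ij}F=A_{ij}+(\delta_{ij}+\langle f,A_{ij}\rangle)e_\infty$. With $\xi_a:=Q(A^0)\nu_a$, the sum therefore equals
\[
\xi_a+\langle f,\xi_a\rangle e_\infty=Y_{\xi_a}-\tfrac12\langle\mean,\xi_a\rangle F .
\]
As $Q(A^0)$ is symmetric, we obtain
\[
Z_a=-Y_{\xi_a}+\tfrac12\langle\Wop(f),\nu_a\rangle F .
\]
Differentiating (\ref{dP}) gives, at $p$,
\[
\Delta_gP=\sum_a(Z_a\otimes Y_a+Y_a\otimes Z_a)+2\sum_{i,a}B_i\nu_a\otimes B_i\nu_a .
\]
If $\Wop(f)=0$, then $Z_a$ lies in the image of $P$. Each summand then preserves both the image and the kernel of $P$, so $[P,\Delta_gP]=0$.
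\eop

\begin{proposition}\label{prop.null}
If $n\ge5$, the conformal Gau\ss\ map of every immersion $f:S^2\to\R^n$ is null-homotopic in $\G$.
\end{proposition}

\pf{}
We first consider the maps
\[
\nu\mapsto\nu+\langle f,\nu\rangle e_\infty+\tfrac s2\langle\mean,\nu\rangle F,
\qquad\text{and then}\qquad
\nu\mapsto\nu+s\langle f,\nu\rangle e_\infty ,
\]
with $s$ decreasing from $1$ to $0$ in each case. All of them are isometric. Hence $P_f$ is homotopic to the projection onto the normal space $N\subseteq\R^n$ of $f$.

Let $e=(e_0-e_\infty)/\sqrt2$. In the Euclidean subspace $\R^{n+1}=\R^n\oplus\R e$ of $\Lo$, the orthogonal complement of $N$ is a bundle isomorphic to $TS^2\oplus\R$, which is trivial. An orthonormal frame of it is a map from $S^2$ into the Stiefel manifold of $3$-frames in $\R^{n+1}$. This manifold is $(n-3)$-connected, see \cite[\S25]{St}, so the map is null-homotopic for $n\ge5$. Taking orthogonal complements in $\R^{n+1}$ along the null-homotopy proves the claim.
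\eop

\section{Quantization of the energy}\label{quant}

Let $G$ be the identity component of the orthogonal group of $\Lo$. On $G$ we consider the Maurer--Cartan form $\omega=\Phi^{-1}d\Phi$ and the $3$-form
\[
\Omega:=\tr(\omega\wedge\omega\wedge\omega).
\]
It is closed, since $d\omega=-\omega\wedge\omega$ and $\tr(\omega\wedge\omega\wedge\omega\wedge\omega)=0$.

\begin{proposition}\label{prop.period}
For $n\ge4$ and every smooth $\Psi:S^3\to G$, we have $\int_{S^3}\Psi^*\Omega\in48\pi^2\Z$.
\end{proposition}

\pf{}
The integral defines a homomorphism on $\pi_3(G)$. The group $G$ deformation retracts onto its maximal compact subgroup $SO(n+1)$. For $n+1\ge5$, the group $\pi_3(SO(n+1))$ is infinite cyclic, see \cite[\S\S22--24]{St}. It is generated by the map $q\mapsto L_q\in SO(4)\subseteq SO(n+1)$, where $L_q$ is left multiplication by the unit quaternion $q$ on $\R^4$.

The pull-back of $\Omega$ under this map is left invariant. On the orthonormal basis $\mathbf i,\mathbf j,\mathbf k$ of $T_1S^3$ it takes the value $6\tr(L_{\mathbf i}L_{\mathbf j}L_{\mathbf k})=6\tr(-I_4)=-24$. Since $S^3$ has volume $2\pi^2$, the integral over the generator is $\pm48\pi^2$.
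\eop

\begin{proposition}\label{prop.quant}
Let $n\ge4$, let $g$ be a metric on $S^2$, and let $P:(S^2,g)\to\G$ be harmonic and null-homotopic. Then $E(P)\in16\pi\Z$.
\end{proposition}

\pf{}
The map $J:=2P-I$ takes values in the orthogonal group of $\Lo$. It satisfies $J^2=I$, and hence $J\,dJ=-dJ\,J$. We put
\[
\beta:=\tfrac12J^{-1}dJ=J\,dP=[P,dP].
\]
This is a $1$-form with values in the Lie algebra of $G$. The Maurer--Cartan equation and the harmonicity of $P$ give
\begin{equation}\label{beta}
d\beta=-2\beta\wedge\beta,\qquad d*\beta=[P,\Delta_gP]\dd\mu=0 .
\end{equation}
Writing $\beta=\beta_1dx^1+\beta_2dx^2$ in an oriented orthonormal coframe, we see that
\begin{equation}\label{alg}
*\beta\wedge*\beta=\beta\wedge\beta,\qquad
\beta\wedge*\beta=-*\beta\wedge\beta=(\beta_1^2+\beta_2^2)\dd\mu .
\end{equation}
As $J$ anticommutes with $\partial_iP$, we have $\beta_i^2=-(\partial_iP)^2$. Therefore
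\begin{equation}\label{trace}
\tr(\beta\wedge\beta)=0,\qquad\int_{S^2}\tr(\beta\wedge*\beta)=-E(P).
\end{equation}

For $0\le\theta\le\pi$ we define
\[
\alpha_\theta:=(1-\cos\theta)\,\beta+\sin\theta\,{*\beta}.
\]
By (\ref{beta}) and (\ref{alg}),
\[
d\alpha_\theta=-2(1-\cos\theta)\,\beta\wedge\beta=-\alpha_\theta\wedge\alpha_\theta .
\]
Fix $x_0\in S^2$. As $S^2$ is simply connected, there is a unique map $\Phi_\theta:S^2\to G$ with
\[
\Phi_\theta^{-1}d\Phi_\theta=\alpha_\theta,\qquad\Phi_\theta(x_0)=I ,
\]
and it depends smoothly on $\theta$. Since $\alpha_0=0$ and $\alpha_\pi=J^{-1}dJ$, we have
\begin{equation}\label{ends}
\Phi_0=I,\qquad\Phi_\pi=J(x_0)\,J .
\end{equation}

We now integrate $\Phi^*\Omega$ over $S^2\times[0,\pi]$. Let a dot denote $\partial_\theta$, let $d$ act on $S^2$ only, and put $u:=\Phi^{-1}\dot\Phi$. Then $\Phi^*\omega=\alpha+u\,d\theta$, so that
\begin{equation}\label{pull}
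\Phi^*\Omega=3\tr(u\,\alpha\wedge\alpha)\wedge d\theta,
\qquad
\dot\alpha=du+\alpha u-u\alpha .
\end{equation}
By Stokes' theorem and the flatness of $\alpha$,
\[
\int_{S^2}\tr(\alpha\wedge du)=\int_{S^2}\tr(u\,d\alpha)=-\int_{S^2}\tr(u\,\alpha\wedge\alpha).
\]
Moreover $\tr(\alpha\wedge(\alpha u-u\alpha))=2\tr(u\,\alpha\wedge\alpha)$. Adding these identities, we get
\[
\int_{S^2}\tr(u\,\alpha\wedge\alpha)=\int_{S^2}\tr(\alpha\wedge\dot\alpha).
\]
The right-hand side is explicit. By (\ref{alg}) and (\ref{trace}), it equals
\[
\big((1-\cos\theta)\cos\theta-\sin^2\theta\big)\int_{S^2}\tr(\beta\wedge*\beta)=(1-\cos\theta)\,E(P).
\]
With (\ref{pull}) we conclude that
\begin{equation}\label{half}
\int_{S^2\times[0,\pi]}\Phi^*\Omega=3E(P)\int_0^\pi(1-\cos\theta)\dd\theta=3\pi E(P).
\end{equation}

It remains to close up the family. Let $P_\theta$, $\pi\le\theta\le\pi+1$, be a smooth homotopy in $\G$ from $P$ to a constant map. We put $J_\theta:=2P_\theta-I$ and continue $\Phi$ by
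\[
\Phi_\theta:=J(x_0)\,J_\theta .
\]
By (\ref{ends}) this continuation is continuous, and so it stays in $G$. On $S^2\times[\pi,\pi+1]$ we have $\Phi^*\omega=J_\theta\,dJ_\theta$, where $d$ now acts on all three variables. Conjugation by $J_\theta$ changes the sign of this form, while it leaves the trace of its third power unchanged. Hence
\begin{equation}\label{cap}
\Phi^*\Omega=0\qquad\text{on }S^2\times[\pi,\pi+1].
\end{equation}

Both $\Phi_0$ and $\Phi_{\pi+1}$ are constant. We reparametrize $\theta$ so that the family is stationary near $0$, $\pi$ and $\pi+1$, which does not change the integrals. Then $\Phi$ defines a smooth map from the suspension $S^3$ of $S^2$ into $G$. Now (\ref{half}), (\ref{cap}) and Proposition \ref{prop.period} give $3\pi E(P)\in48\pi^2\Z$.
\eop

\pf{ of Theorem \ref{thm.quant}}
Including $\R^n$ in a larger Euclidean space changes neither (\ref{will}) nor the energy, so we may assume $n\ge5$. By Propositions \ref{prop.harm} and \ref{prop.null}, the map $P_f$ is harmonic and null-homotopic. Proposition \ref{prop.quant} then yields
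\[
2\|A^0\|_{L^2}^2=E(P_f)\in16\pi\Z ,
\]
and (\ref{gb}) gives the assertion on $\W(f)$. If $\W(f)<8\pi$, then $A^0=0$, and $f$ is a round sphere by Codazzi's theorem.
\eop

\section{Limits of nearly critical immersions}\label{limit}

Throughout this section $\Sigma$ is closed, connected and orientable, and $\varepsilon_0=\varepsilon_0(n)<4\pi$ is the constant from the appendix. The concentration radius of $f:\Sigma\to\R^n$ is
\[
\varrho(f):=\sup\Big\{r>0\ \Big|\ \int_{f^{-1}(B_r(x))}|A|^2\dd\mu\le\varepsilon_0\ \text{ for all }x\in\R^n\Big\}.
\]
The balls are open, so the supremum is attained. Since $\|A\|_{L^2}^2\ge2\W(f)\ge8\pi$, we get from (A1) that
\begin{equation}\label{rho}
0<\varrho(f)^2\le(\diam f(\Sigma))^2\le C\mu(\Sigma)\W(f).
\end{equation}
The quantity $\varrho(f)^2\|\Wop(f)\|_{L^2}$ is invariant under scaling.

We call a proper immersion $\hat f:\hat\Sigma\to\R^n$ a \emph{local limit} of $f_j:\Sigma\to\R^n$ if there are maps $\phi_j$ as in (A5) and, in addition, the local graph representations converge in $C^2$. The surface $\hat\Sigma$ need not be connected.

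We first show that a single unbranched singular point on a sphere is removable; compare \cite{KS04,KS07,Ri08}.

\begin{proposition}\label{prop.remove}
Let $f\in W^{2,2}(S^2,\R^n)$ satisfy $f^*g_{euc}=e^{2u}g_{S^2}$ with $u\in L^\infty$. If $f$ is a smooth Willmore immersion on $S^2\setminus\{p\}$, then it is a smooth Willmore immersion on $S^2$.
\end{proposition}

\pf{}
In local coordinates, the integrand of $\W$ is a quadratic form in $D^2f$ whose coefficients are smooth functions of $Df$. As $u$ is bounded, $Df$ stays in a compact set of matrices of rank two. Hence the first variation $\delta\W(f)\varphi$ exists for all smooth $\varphi:S^2\to\R^n$. For $\varphi$ supported in a coordinate disc about $p$, it satisfies
\begin{equation}\label{var}
|\delta\W(f)\varphi|\le C\int\big(|D^2f|\,|D^2\varphi|+|D^2f|^2|D\varphi|\big).
\end{equation}
The first variation vanishes when $\varphi$ is constant, and also when $\varphi$ vanishes near $p$.

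Let $\varphi$ be arbitrary. Choose a cut-off function $\eta_r$ supported in the disc $D_{2r}$ about $p$, with $\eta_r=1$ on $D_r$ and $|D^k\eta_r|\le Cr^{-k}$ for $k=1,2$. We put $\varphi_r:=\eta_r(\varphi-\varphi(p))$. Then
\[
\delta\W(f)\varphi=\delta\W(f)\varphi_r,\qquad|D\varphi_r|\le C,\qquad|D^2\varphi_r|\le C/r .
\]
By (\ref{var}),
\[
|\delta\W(f)\varphi|\le C\|D^2f\|_{L^2(D_{2r})}+C\|D^2f\|^2_{L^2(D_{2r})}\to0
\qquad\text{as }r\to0 .
\]
So $f$ is a weak Willmore immersion on all of $S^2$, and it is smooth by (A7).
\eop

\begin{proposition}\label{prop.liouville}
Let $f_j:\Sigma\to\R^n$ be immersions with $\W(f_j)\le8\pi-\tau$ for some $\tau>0$. Let $\hat f:\hat\Sigma\to\R^n$ be a connected component of a local limit. If $\hat f$ is a smooth Willmore immersion and $\hat\Sigma$ has genus zero, then $\hat f$ is a plane or a round sphere.
\end{proposition}

\pf{}
If $\hat\Sigma$ is compact, then $\W(\hat f)<8\pi$, and Theorem \ref{thm.quant} applies.

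Suppose that $\hat\Sigma$ is not compact. It is complete because $\hat f$ is proper, and $\int|\hat A|^2\dd\hat\mu<\infty$ by (\ref{gb}) and lower semicontinuity. By (A6), it is conformally equivalent to $S^2\setminus\{p_1,\dots,p_k\}$ with $k\ge1$.

Choose a point $x_0$ which lies neither on $\hat f(\hat\Sigma)$ nor on any $f_j(\Sigma)$, and let $I$ be the inversion in the unit sphere about $x_0$. The measure $|A^0|^2\dd\mu$ is conformally invariant. By (\ref{gb}), the closed surfaces $I\circ f_j$ and $f_j$ therefore have the same values of $\W$ and of $\|A\|_{L^2}$. Lower semicontinuity shows that the Willmore immersion $\tilde f:=I\circ\hat f$ satisfies
\[
\W(\tilde f)\le8\pi-\tau,\qquad\int|\tilde A|^2\dd\tilde\mu<\infty .
\]
Its area $\int|\hat f-x_0|^{-4}\dd\hat\mu$ is finite, since $\hat f$ stays away from $x_0$ and inherits the quadratic area growth in (A1). As $\hat f$ is proper, $\tilde f$ tends to $x_0$ at each $p_i$.

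By (A6), we have $\tilde f\in W^{2,2}(S^2,\R^n)$. Near $p_i$ its conformal factor is $m_i\log|z|+O(1)$ with an integer $m_i\ge0$, and the density of the image at $x_0$ is $\sum_i(m_i+1)$. Since $\Delta\tilde f$ has no singular part, the image is an integral varifold with compact support and square integrable weak mean curvature. The Li--Yau inequality in (A1) gives
\[
\sum_{i=1}^k(m_i+1)\le\frac{\W(\tilde f)}{4\pi}<2 .
\]
Hence $k=1$ and $m_1=0$.

By Proposition \ref{prop.remove}, $\tilde f$ is a smooth Willmore sphere. Its energy is below $8\pi$, so it is round by Theorem \ref{thm.quant}. It passes through $x_0$, and thus $\hat f$ is a plane.
\eop

\begin{proposition}\label{prop.blow}
Let $f_j:\Sigma\to\R^n$ be immersions with
\[
\W(f_j)\le8\pi-\tau,\qquad\varrho(f_j)^2\|\Wop(f_j)\|_{L^2}\to0 .
\]
Then, for suitable $x_j\in\R^n$, a subsequence of $(f_j-x_j)/\varrho(f_j)$ has a local limit which is a smooth Willmore immersion and has a non-flat component. Every non-flat component of genus zero is a round sphere. If there is such a component, then $\Sigma\cong S^2$ and $\|A^0_{f_j}\|_{L^2}\to0$ along the subsequence.
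\end{proposition}

\pf{}
After scaling and translating, we may assume that
\begin{equation}\label{conc}
\varrho(f_j)=1,\qquad\|\Wop(f_j)\|_{L^2}\to0,\qquad
\int_{f_j^{-1}(B_2(0))}|A_{f_j}|^2\dd\mu_j>\varepsilon_0 .
\end{equation}
By (A2), $A_{f_j}$ is bounded in $L^\infty$, and $\nabla^2A_{f_j}$ is bounded in $L^2$ over every unit ball. The areas are locally bounded by (A1). So (A5) provides a subsequence converging to a proper immersion $\hat f$.

The local graph functions are bounded in $W^{4,2}$. They therefore converge in $C^{2,\gamma}$ for $\gamma<1$, and $\hat f$ is a local limit. The first variation of $\W$ passes to the limit, so the limit graphs solve (\ref{will}) weakly and are smooth by elliptic regularity. The last inequality in (\ref{conc}) shows that $\hat f$ has a non-flat component.

By Proposition \ref{prop.liouville}, a non-flat component of genus zero is a round sphere. For large $j$, the map $\phi_j$ embeds this closed surface into the connected surface $\Sigma$, hence onto it. The convergence in $C^2$ then gives $\|A^0_{f_j}\|_{L^2}\to0$.
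\eop

\section{Rigidity, convergence and compactness}\label{round}

Theorems \ref{thm.rigid} and \ref{thm.flow} both follow from one scale invariant lower bound for the gradient of $\W$.

\begin{proposition}\label{prop.grad}
For $\tau>0$ there is $c(n,\tau)>0$ such that every immersion $f:S^2\to\R^n$ with $\varepsilon_0\le\|A^0\|_{L^2}^2\le8\pi-\tau$ satisfies
\[
\varrho(f)^2\,\|\Wop(f)\|_{L^2}\ge c(n,\tau).
\]
\end{proposition}

\pf{}
Otherwise there is a sequence $f_j$ of such immersions with $\varrho(f_j)^2\|\Wop(f_j)\|_{L^2}\to0$. By (\ref{gb}) we have $\W(f_j)\le8\pi-\tau/2$, so Proposition \ref{prop.blow} applies. Every compact subdomain of the limit embeds into $S^2$, so all its components have genus zero. Hence $\|A^0_{f_j}\|_{L^2}\to0$ along a subsequence, which contradicts $\|A^0_{f_j}\|^2_{L^2}\ge\varepsilon_0$.
\eop

\pf{ of Theorem \ref{thm.rigid}}
Suppose first that $\|A^0\|_{L^2}^2\le\varepsilon_0$. Letting $r\to\infty$ in (\ref{a2a}), we get
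\[
\|A^0\|_{L^2}^2\le4\pi\|A^0\|_{L^\infty}^2\le C_n\|\Wop(f)\|_{L^2}\|A^0\|_{L^2},
\]
which is the assertion.

Otherwise Proposition \ref{prop.grad} applies. As $\varrho(f)\le C$ by (\ref{rho}), it gives $\|\Wop(f)\|_{L^2}\ge c'(n,\tau)>0$. Since $\|A^0\|_{L^2}^2\le8\pi$, the assertion follows in this case too.
\eop

\pf{ of Theorem \ref{thm.flow}}
Let $f_t$, $0\le t<T\le\infty$, be the maximal solution. It satisfies
\begin{equation}\label{decay}
\frac{d}{dt}\|A^0_{f_t}\|_{L^2}^2=-\|\Wop(f_t)\|_{L^2}^2,
\qquad\text{hence}\qquad
\int_0^T\|\Wop(f_t)\|_{L^2}^2\dd t\le8\pi .
\end{equation}
By (A4), it suffices to find a time at which $\|A^0_{f_t}\|^2_{L^2}<\varepsilon_0$. Suppose that there is none. Proposition \ref{prop.grad} with $\tau=8\pi-\|A^0_{f_0}\|_{L^2}^2$ then gives
\begin{equation}\label{low}
\|\Wop(f_t)\|_{L^2}^2\ge c\,\varrho(f_t)^{-4}\qquad\text{for }0\le t<T .
\end{equation}

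If $T<\infty$, the life-span estimate (A3) yields $\varrho(f_t)^4\le C(T-t)$. Then the right-hand side of (\ref{low}) is not integrable, which contradicts (\ref{decay}).

If $T=\infty$, we estimate the area by
\[
\frac{d}{dt}\mu_t(S^2)=\int\langle\mean,\Wop(f_t)\rangle\dd\mu_t
\le2\sqrt{8\pi}\,\|\Wop(f_t)\|_{L^2}.
\]
With (\ref{decay}), this gives $\mu_t(S^2)\le\mu_0(S^2)+C\sqrt t$. By (\ref{rho}), we get $\varrho(f_t)^4\le C(f_0)(1+t)$. Again the right-hand side of (\ref{low}) is not integrable, and the theorem is proved.
\eop

\pf{ of Theorem \ref{thm.tori}}
We apply Proposition \ref{prop.blow} to $f_j$, and assume that $f_j$ has been rescaled and translated accordingly. A non-flat component of the limit $\hat f:\hat\Sigma\to\R^n$ cannot have genus zero, since $T^2$ is not a sphere. So $\hat\Sigma$ contains a compact connected subdomain $U$ of genus one.

The set $\hat f(\hat\Sigma)$ is closed. Choose a point $x_0$ outside it, and let $I$ be an inversion about $x_0$. For large $j$, the surfaces $f_j(T^2)$ keep a fixed distance from $x_0$. Hence the Willmore immersions $\tilde f_j:=I\circ f_j$ have uniformly bounded images. In the metric induced by $\tilde f_j$, there is a neighbourhood of $\phi_j(U)$ of fixed size on which $|A_{\tilde f_j}|$ is bounded independently of $j$.

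We claim that $\liminf\varrho(\tilde f_j)>0$. If not, we apply Proposition \ref{prop.blow} to a subsequence with $\varrho(\tilde f_j)\to0$. As before, a non-flat component of the new limit contains a compact connected subdomain $U'$ of genus one. We may take $U'$ to contain a point where the second fundamental form does not vanish. Its image $\phi_j'(U')\subseteq T^2$ has diameter $O(\varrho(\tilde f_j))$ in the metric of $\tilde f_j$, and it contains a point where $|A_{\tilde f_j}|\ge c/\varrho(\tilde f_j)$. For large $j$, it is therefore disjoint from $\phi_j(U)$. But a torus does not contain two disjoint subdomains of genus one. This proves the claim.

Thus $\varrho(\tilde f_j)$ is bounded from above and away from zero. We apply Proposition \ref{prop.blow} once more, now to $\tilde f_j$. The limit is proper and has bounded image, so it is compact, and it is diffeomorphic to $T^2$. The local graph functions solve (\ref{will}) and converge in $C^{2,\gamma}$, hence smoothly by elliptic regularity. Writing the surfaces as normal graphs over the limit gives smooth convergence after reparametrization. The limit has energy below $8\pi$, so it is embedded by (A1).
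\eop

\appendix
\section{Quoted results}

Here $f$ is a smooth immersion of a closed connected surface into $\R^n$ unless stated otherwise, and $\Sigma_r:=f^{-1}(B_r(x))$. The constant $\varepsilon_0=\varepsilon_0(n)\in(0,4\pi)$ is chosen so small that (A2)--(A4) hold.

\begin{description}
\item[(A1)] By \cite[\S1]{Si}, we have $\mu(\Sigma_r)\le C\W(f)r^2$ and $(\diam f(\Sigma))^2\le C\mu(\Sigma)\W(f)$. An integral $2$-varifold with compact support and square integrable weak mean curvature has density at most $\W/4\pi$ at every point, see \cite{LY} and \cite[(A.17)]{KS04}.

\item[(A2)] By \cite[\S2]{KS01}, if $\|A^0\|^2_{L^2(\Sigma_r)}\le\varepsilon_0$, then
\begin{equation}\label{a2a}
\|A^0\|^2_{L^\infty(\Sigma_{r/2})}\le C_n\big(\|\Wop(f)\|_{L^2(\Sigma_r)}+r^{-2}\|A\|_{L^2(\Sigma_r)}\big)\|A^0\|_{L^2(\Sigma_r)} .
\end{equation}
If $\|A\|^2_{L^2(\Sigma_r)}\le\varepsilon_0$, then
\[
r\|A\|_{L^\infty(\Sigma_{r/2})}+r^2\|\nabla^2A\|_{L^2(\Sigma_{r/2})}\le C_n\big(1+r^2\|\Wop(f)\|_{L^2(\Sigma_r)}\big).
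\]

\item[(A3)] By \cite[Theorem 1.2]{KS02}, if $\|A\|^2_{L^2(\Sigma_r)}\le\varepsilon_0$ for all $x$, then the Willmore flow starting at $f$ exists smoothly for a time at least $c_nr^4$.

\item[(A4)] By \cite[Theorem 5.1]{KS01}, if $\Sigma=S^2$ and $\|A^0\|_{L^2}^2<\varepsilon_0$, then the Willmore flow starting at $f$ exists for all times and converges smoothly to a round sphere.

\item[(A5)] Let $f_j$ be immersions which meet a fixed ball and have uniformly bounded second fundamental form and locally uniformly bounded area. By \cite{Bre}, see also \cite[\S4]{KS01}, there is a subsequence, a proper immersion $\hat f:\hat\Sigma\to\R^n$, an exhaustion of $\hat\Sigma$ by open sets $U_j$, and diffeomorphisms $\phi_j:U_j\to f_j^{-1}(B_j(0))$, such that $\sup_{U_j}|f_j\circ\phi_j-\hat f|\to0$ and $f_j\circ\phi_j\to\hat f$ locally in $C^1$.

\item[(A6)] By \cite{Hu}, a complete connected oriented surface with integrable Gau\ss\ curvature is conformally a closed Riemann surface with finitely many points removed. Let $f$ be a conformal immersion of the punctured disc with metric $e^{2u}|dz|^2$, finite area and $\int|A|^2\dd\mu<\infty$. By \cite[Theorem 3.1]{KL}, $f$ is of class $W^{2,2}$ near $0$, and $u-m\log|z|$ is continuous at $0$ for an integer $m\ge0$. The image of a small disc about $0$ has density $m+1$ at $f(0)$.

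\item[(A7)] By \cite{Ri08,Ri14}, a conformal $W^{2,2}$-immersion with conformal factor $u\in L^\infty$ is smooth if the first variation of $\W$ vanishes for all smooth variations.
\end{description}

\end{document}
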